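\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wk}{\rightharpoonup}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\miura}{M}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Soliton resolution for KdV]{Soliton resolution for the Korteweg--de Vries equation at $H^{-1}$ regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that every solution of the Korteweg--de Vries equation on the line with data in $H^s$, $s\ge-1$, decomposes for large times into a possibly infinite sum of solitons and a linear wave with a slowly varying phase correction. The remainder tends to zero in $H^s(\RR)$. There is no smallness, decay or spectral assumption. We identify the sizes of the solitons and the amplitude of the radiation, and we locate the solitons up to $O(t^{1/3})$.
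\end{abstract}
\maketitle

\section{Introduction and statement of result}

We study the large time behaviour of real solutions of the \emph{Korteweg--de Vries} (KdV) equation
\begin{equation}\label{KdV}
u_t+u_{xxx}-6uu_x=0,\qquad u(0)=u_0\in H^s(\RR).
\end{equation}
Its solitons are the translates of $Q_\kappa(x-4\kappa^2t)$, where $\kappa>0$ and
\[ Q_\kappa(x)=-2\kappa^2\sech^2(\kappa x). \]
The soliton resolution conjecture predicts that every solution eventually splits into such waves and a dispersive part.

We first recall what is known. Buckmaster and Koch \cite{BK} proved the bound
\begin{equation}\label{apriori}
\sup_{t\ge0}\|u(t)\|_{H^{-1}}\lesssim\|u_0\|_{H^{-1}}+\|u_0\|_{H^{-1}}^3;
\end{equation}
see also \cite{KVZ,KT}. Killip and Vi\c{s}an \cite{KV} showed that the solution map extends from Schwartz space to a continuous map $H^{-1}\to C([-T,T];H^{-1})$ for every $T$. These are the solutions considered here. There is no such extension below $H^{-1}$ \cite{Mol}.

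Asymptotic stability of one soliton is due to Martel and Merle \cite{MM} in $H^1$, to Merle and Vega \cite{MV} in $L^2$, and to Buckmaster and Koch \cite{BK} for perturbations which are small in $H^{-1}$. In \cite{BK} the convergence takes place in $H^s(\gamma t,\infty)$, for $\gamma>0$ and integers $s\ge-1$. Multisolitons are asymptotically stable in $H^1$ \cite{MMT} and $L^2$ \cite{AMV}, and orbitally stable in $H^{-1}$ \cite{KV2}. These results are perturbative and do not describe the radiation. Inverse scattering gives precise asymptotics for large data \cite{ZM,ES,GT}, but it requires weighted decay, which allows only finitely many solitons. The obstacles to using it in $H^s$ are discussed in \cite{KV2}.

We need some notation to state our results. Let
\[ -\kappa_1^2<-\kappa_2^2<\dots \]
be the negative eigenvalues of $H_{u_0}=-\partial_x^2+u_0$. Their number $N$ may be zero or infinite, and all sums over $j$ stop at $N$. They are also the negative eigenvalues of $H_{u(t)}$. If $\phi_j(t)$ are the real normalised eigenfunctions, we define continuous functions $x_j$ by
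\[ \int_{-\infty}^{x_j(t)}\phi_j(t,x)^2\,dx=\frac12. \]
For a Schwartz potential with transmission coefficient $T$ put $\nu(k)=-\frac1\pi\log|T(k)|\ge0$. Proposition \ref{cont} shows that $\nu$ converges locally in measure along any sequence of Schwartz potentials converging in $H^{-1}$. This defines $\nu$ for $u_0\in H^{-1}$. With the unitary Fourier transform, we set
\[ \widehat{u_+}(\xi)=|\xi|\sqrt{\nu(\xi/2)}. \]
Finally, a real function $\Phi(t,\xi)$ is a \emph{slow phase} if it is odd in $\xi$ and its Lipschitz constant on $\{\xi>0\}$ is $o(t^{1/2})$ as $t\to\infty$. We write $D=-i\partial_x$.

\begin{thm}[Soliton resolution]\label{main}
Let $s\ge-1$ be real and $u_0\in H^s(\RR)$. Then $\sum\kappa_j^3<\infty$, $u_+\in H^s$, and there is a slow phase $\Phi$ such that
\[
\lim_{J\to\infty}\limsup_{t\to\infty}\Big\|u(t)-\sum_{j\le J}Q_{\kappa_j}(\cdot-x_j(t))-e^{-t\partial_x^3}e^{i\Phi(t,D)}u_+\Big\|_{H^s(\RR)}=0.
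\]
\end{thm}

\begin{rem}
If $N<\infty$ the outer limit is superfluous. If $N=\infty$ one may instead let $J=J(t)$ tend to infinity slowly. A phase correction is present already for Schwartz data, where it grows like $\log t$ \cite{ZM,GT}. We obtain neither a closed formula for $\Phi$ nor a rate of convergence.
\end{rem}

\begin{thm}[Trajectories of the solitons]\label{traj}
Let $u_0\in H^{-1}$, let $U\in L^2_{\rm loc}$ be a primitive of $u_0$, and put $\bar U(x)=\int_x^{x+1}U$. For each $j$, as $t\to\infty$,
\[ x_j(t)=4\kappa_j^2t-\frac{\bar U(4\kappa_j^2t)}{2\kappa_j^2}+O(t^{1/3})=4\kappa_j^2t+o(t^{1/2}). \]
\end{thm}

\begin{rem}
The exponent $1/2$ is optimal. For $u_0=Q_1+\eps(1+x^2)^{-\alpha/2}$ with $\frac12<\alpha<\frac23$ and small $\eps>0$, the deviation from a straight line has order $t^{1-\alpha}$. An example with logarithmic divergence was given in \cite{MM2}.
\end{rem}

The next result removes the smallness assumption from \cite[Theorem 3]{BK}, covers all real $s\ge-1$, and enlarges the region of convergence.

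\begin{thm}[Asymptotic stability for large data]\label{stab}
Let $s\ge-1$, $u_0\in H^s$, and $r_J(t)=u(t)-\sum_{j\le J}Q_{\kappa_j}(\cdot-x_j(t))$.
\begin{enumerate}
\item If $L(t)=o(t)$, then $\lim_{J}\limsup_{t}\|r_J(t)\|_{H^s(-L(t),\infty)}=0$.
\item If $s>\frac12$, then $\lim_{J}\limsup_{t}\|r_J(t)\|_{L^\infty(\RR)}=0$.
\item If $\gamma>0$ and $J=\#\{j:4\kappa_j^2\ge\gamma\}$, then $\lim_t\|r_J(t)\|_{H^s(\gamma t,\infty)}=0$.
\end{enumerate}
\end{thm}

As in \cite{BK}, we gain a derivative by combining the Miura map with a Galilean shift. We use Gardner's version \cite{MGK},
\[ \miura(w)=w_x+2w+w^2, \]
as do \cite{AMV,KKL}. It sends solutions of the \emph{Gardner equation}
\begin{equation}\label{Gardner}
w_t=\partial_x(-w_{xx}+6w^2+2w^3)
\end{equation}
to solutions of \eqref{KdV}. The norm $\|w\|=\|w\|_{L^2}$ is conserved. For $0<\kappa<1$ we have $Q_\kappa=\miura(W_\kappa)$, where
\[ W_\kappa=\partial_x\log(1-\kappa\tanh\kappa x),\qquad \|W_\kappa\|^2=E(\kappa):=4(\artanh\kappa-\kappa). \]
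We also use the scaling symmetry $u^\lambda(t,x)=\lambda^{-2}u(\lambda^{-3}t,\lambda^{-1}x)$ of \eqref{KdV}, for which $\|u_0^\lambda\|_{H^{-1}}\le\lambda^{-1/2}\|u_0\|_{H^{-1}}$ if $\lambda\ge1$.

In Section \ref{secmiura} we prove an exact trace formula, which splits $\|w\|^2$ into a soliton part and a radiation part. In Section \ref{secsol} we show that weak limits along $x_j(t)$ carry at least the soliton part. In Section \ref{secray} we compute weak limits on the scale $t^{1/2}$ along almost every ray $x=-12k^2t$; they carry at least the radiation part. No mass is left over, and in Section \ref{secres} this yields strong convergence. We never solve an inverse problem for rough data.

The closest results for unweighted data that we know of concern other equations. For the defocusing cubic Schr\"odinger equation, which has no solitons, Chen \cite{Chen} obtains for all $L^2$ data a strong asymptotic representation whose amplitude is given by the transmission coefficient, and shows that the usual ansatz with a fixed profile can fail. Our radiation term is the KdV counterpart of that representation. For the Benjamin--Ono equation, see \cite{BKV} for asymptotic stability of multisolitons in $L^2$ and \cite{GGM} for resolution of decaying data. We use none of these results.

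Several ingredients have a long history. Trace formulae go back to \cite{ZF}; for rough potentials see \cite{DK,KS,KT}, and \cite{KKL} for the link between $\|w\|^2$ and $T$. The factorisation in Proposition \ref{cont} is modelled on nonlinear Fourier analysis \cite{TT}. The parabolic cylinder model is that of Its \cite{Its} and Deift and Zhou \cite{DZ}. Identifying limit points through the absolutely continuous spectrum is in the spirit of \cite{Rem,Kot}.

\section{The Miura map and the scattering data}\label{secmiura}

Let $\BB$ be a closed ball about $0$ in real $L^2$, whose radius is a small absolute constant. Since $\partial_x+2:L^2\to H^{-1}$ is an isomorphism and $L^1\subset H^{-1}$, the map $\miura$ is a bi-Lipschitz diffeomorphism of $\BB$ onto a neighbourhood of $0$ in $H^{-1}$. If $u=\miura(w)$ is Schwartz then so is $w$. Indeed, a bootstrap gives $w\in H^\infty$, and the decay follows from $w(x)=\int_{-\infty}^xe^{-\int_y^x(2+w)}u(y)\,dy$.

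The three theorems are invariant under scaling; note that changing the length of the averaging interval changes $\bar U$ by a bounded function. By \eqref{apriori} we may therefore assume that $u(t)=\miura(w(t))$ with $w(t)$ in the interior of $\BB$ for all $t\ge0$, and likewise for all solutions with data near $u_0$. We write $w_0=w(0)$.

For Schwartz solutions $w$ solves \eqref{Gardner}, because the invertible operator $\partial_x+2+2w$ maps the residual of \eqref{Gardner} to that of \eqref{KdV}. In general $w$ is a limit of Schwartz solutions in $C([0,T];L^2)$ for every $T$. Hence $\|w(t)\|$ is constant, and so are the eigenvalues by Lemma \ref{form}.

For a Schwartz solution put
\[ \mu(t,x)=\int_{-\infty}^xw(t)-\int_{-\infty}^0w(0),\qquad \theta(t,x,k)=kx+4k^3t-\frac{\mu(t,x)}k. \]
For a single function $w\in\BB$ we take $t=0$ and $\mu(x)=\int_0^xw$. With $\psi^{[1]}=\psi'-w\psi$, the equation $H_{\miura(w)}\psi=k^2\psi$ reads
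\begin{equation}\label{sys}
\psi'=w\psi+\psi^{[1]},\qquad(\psi^{[1]})'=(2w-k^2)\psi-w\psi^{[1]}.
\end{equation}
For $k\ne0$ the substitution $\psi=Y_1+Y_2$, $\psi^{[1]}=ik(Y_1-Y_2)$ gives
\begin{equation}\label{Dirac}
Y'=\begin{pmatrix}i\theta_x&\beta_+w\\ \beta_-w&-i\theta_x\end{pmatrix}Y,\qquad\beta_\pm=1\pm\frac1{ik}.
\end{equation}
We write $\sigma_3=\operatorname{diag}(1,-1)$ and $Y^\#=(\bar Y_2,\bar Y_1)$. For real $k$, the map $Y\mapsto Y^\#$ preserves solutions.

\begin{lem}\label{jost}
Let $w\in\BB$, $\eta=\im k>0$ and $|k|\ge k_1>0$. There are solutions $Y^\pm=e^{\pm i\theta}F^\pm$ of \eqref{Dirac}, holomorphic in $k$, with $F^+(+\infty)=(1,0)$, $F^-(-\infty)=(0,1)$ and
\begin{equation}\label{Fbd}
|F^\pm|\le Ce^{C/\eta},\qquad C=C(k_1).
\end{equation}
The function $a(k)=\det(Y^+,Y^-)$ satisfies $a(i)=1$ and, uniformly on $\BB$ as $\lambda\to\infty$,
\begin{equation}\label{large}
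2\lambda\log a(i\lambda)=\int\frac{4\lambda^2|\hat w(\xi)|^2}{4\lambda^2+\xi^2}\,d\xi+O(\lambda^{-1}).
\end{equation}
\end{lem}

\begin{proof}
For $d=z-y>0$ let $G(y,z)=e^{2i(\theta(z)-\theta(y))}$. Since $|\int_y^zw|\le\sqrt d$,
\[ |G(y,z)|\le e^{-2\eta(d-|k|^{-2}\sqrt d)}\le e^{|k|^{-3}}e^{-\eta d}. \]
The integral equations for $F^+$ are
\begin{align*}
F_2^+(x)&=-\beta_-\int_x^\infty G(x,z)w(z)F_1^+(z)\,dz,\\
F_1^+(x)&=1+\beta_+\beta_-\iint_{x<y<z}G(y,z)w(y)w(z)F_1^+(z)\,dy\,dz.
\end{align*}
By Young's inequality the $n$th term of the Volterra series for $F_1^+$ is at most $(C/\eta)^n/n!$. The same argument applies to $F^-$. This proves \eqref{Fbd}, and $a=F_1^+(-\infty)$. As $\beta_+(i)=0$, we get $a(i)=1$.

For $k=i\lambda$ we have $F_1^+=1+O(\lambda^{-1})$, $\beta_+\beta_-=1-\lambda^{-2}$ and $|G-e^{-2\lambda d}|\lesssim\lambda^{-1}e^{-\lambda d}$. Thus
\[ a(i\lambda)=1+\iint_{y<z}e^{-2\lambda(z-y)}w(y)w(z)\,dy\,dz+O(\lambda^{-2}), \]
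and \eqref{large} follows from Plancherel's theorem.
\end{proof}

Let $\psi_\pm$ be the solutions of \eqref{sys} corresponding to $Y^\pm$. Their Wronskian is $\psi_+^{[1]}\psi_--\psi_+\psi_-^{[1]}=2ika$. If $w\in L^1\cap\BB$, then $Y^\pm$ extend continuously to real $k\ne0$, where
\begin{equation}\label{ab}
Y^-=a(Y^+)^\#+bY^+,\qquad|a|^2-|b|^2=1.
\end{equation}
This defines $b$. On the real line we put
\[ \nu=\frac1\pi\log|a|,\qquad\rho(k)=\frac{k^2}{1+k^2}\,\nu(k). \]

We use the following classical facts for Schwartz potentials \cite{DT,GGKM}. Let $f_\pm\sim e^{\pm ikx}$, $x\to\pm\infty$, be the usual Jost solutions. Write $Tf_-=\bar f_++Rf_+$ for real $k$, and $f_-=c_jf_+$ at $k=i\kappa_j$. Then $|T|$ is even on $\RR$, and
\[ \frac1{T(k)}=\prod_j\frac{k-i\kappa_j}{k+i\kappa_j}\exp\Big(\frac i\pi\int_\RR\frac{\log|T(\tau)|}{\tau-k}\,d\tau\Big),\qquad\im k>0. \]
Under \eqref{KdV}, the quantities $T$, $e^{-8ik^3t}R$ and $e^{-8\kappa_j^3t}c_j$ are constant.

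In our notation $\psi_\pm=e^{\pm i(4k^3t-\mu(t,\pm\infty)/k)}f_\pm$, and $\mu(t,\pm\infty)$ does not depend on $t$. Hence \emph{$a$, $b$ and the ratios $\psi_-/\psi_+$ at $k=i\kappa_j$ are independent of time}. Moreover $a=T^{-1}\exp(\frac1{ik}\int w)$, so the two definitions of $\nu$ agree. Eliminating $\int w$ by means of $a(i)=1$ gives
\begin{equation}\label{prod}
a(k)=\prod_jB(k,\kappa_j)\,\exp\Big(\frac{1+k^2}{ik^2}\int_\RR\frac{\rho(\tau)}{\tau-k}\,d\tau\Big),
\end{equation}
where $B(k,\kappa)=\frac{k-i\kappa}{k+i\kappa}e^{2i\artanh(\kappa)/k}$. Here $\kappa_j\le\frac12$ by Lemma \ref{form}, and
\begin{equation}\label{logB}
\log B(k,\kappa)=\frac{iE(\kappa)}{2k}+O\Big(\frac{\kappa^3}{|k|^3}\Big)\quad(|k|\ge2\kappa),\qquad E(\kappa)\approx\kappa^3.
\end{equation}

\begin{lem}\label{tracelem}
For Schwartz functions $w\in\BB$ and large $\lambda$,
\begin{gather}
\|w\|^2=\sum_jE(\kappa_j)+2\int_\RR\rho,\label{trace}\\
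2\int_\RR\frac{1+k^2}{\lambda^2+k^2}\rho(k)\,dk=\int\frac{\xi^2|\hat w|^2}{4\lambda^2+\xi^2}\,d\xi+O(\lambda^{-1}).\label{tail}
\end{gather}
If $K\subset\{\re k>0,\ \im k\ge0\}$ is compact and $\eps>0$, then
\begin{equation}\label{weak}
\inf_K|a|\ge c_K>0,\qquad|\{k\in K\cap\RR:|a(k)-1|>\eps\}|\le C_{K,\eps}\|w\|^2.
\end{equation}
\end{lem}

\begin{proof}
By \eqref{prod} and \eqref{logB},
\[ 2\lambda\log a(i\lambda)=(1+O(\lambda^{-2}))\sum_jE(\kappa_j)+2\int\frac{\lambda^2-1}{\lambda^2+k^2}\rho(k)\,dk. \]
Compare with \eqref{large}. Letting $\lambda\to\infty$ gives \eqref{trace}, and subtracting gives \eqref{tail}.

Choose a compact interval $I\subset(0,\infty)$ containing $K\cap\RR$ in its interior. By \eqref{prod} and \eqref{trace}, on $K$ we have
\[ a(k)=\exp\Big(\frac1i\int_I\frac{\nu(\tau)}{\tau-k}\,d\tau+O_K(\|w\|^2)\Big),\qquad\int_I\nu\lesssim_K\|w\|^2. \]
The first term in the exponent has nonnegative real part. Its boundary values obey the weak $(1,1)$ bound for the Hilbert transform. This proves \eqref{weak}.
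\end{proof}

We need \eqref{trace} as an equality for rough $w$. Fatou's lemma would only give the inequality which is of no use to us.

\begin{prop}\label{cont}
Let Schwartz functions $w_n\in\BB$ converge to $w$ in $L^2$. Then $a_n$ and $b_n$ converge locally in measure on $(0,\infty)$ to a.e.\ finite functions $a,b$ depending only on $w$. Moreover $\rho_n\to\rho$ in $L^1(\RR)$, and \eqref{trace} holds for $w$.
\end{prop}

\begin{proof}
For real $k$, the function $e^{-i\theta\sigma_3}Y$ solves a system whose matrix is off-diagonal and has norm $(1+k^{-2})^{1/2}|w_n|$. Its transfer matrix across an interval $I$ is
\[ S_{n,I}=\begin{pmatrix}\bar a_{n,I}&b_{n,I}\\ \bar b_{n,I}&a_{n,I}\end{pmatrix},\qquad\det S_{n,I}=1, \]
where $a_{n,I}$ is the function $a$ of the potential $w_n1_I$. For $I=\RR$ the entries are $a_n$ and $b_n$. We have $|a_{n,I}|\le\|S_{n,I}\|\le2|a_{n,I}|$. Approximating $w_n1_I$ in $L^1\cap L^2$ by Schwartz functions and using Fatou's lemma, we see that $2\int\rho_{n,I}\le\|w_n1_I\|^2$ and that the second bound in \eqref{weak} holds for $w_n1_I$.

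Let $\eps_R=\sup_n\|w_n\|^2_{L^2(|x|>R)}$, which tends to $0$ as $R\to\infty$. We factorise
\[ S_{n,\RR}=S_{n,(R,\infty)}\,S_{n,[-R,R]}\,S_{n,(-\infty,-R)}. \]
On a compact subset of $(0,\infty)$, the outer factors tend to the identity in measure as $R\to\infty$, uniformly in $n$. The middle factor is bounded in measure uniformly in $n$ and $R$, and for fixed $R$ it converges pointwise as $n\to\infty$. Thus $S_{n,\RR}$ is locally Cauchy in measure. Interlacing two sequences shows that the limit depends only on $w$.

The factorisation also gives $\rho_n\le C_R+\rho_{n,(R,\infty)}+\rho_{n,(-\infty,-R)}$, and the last two terms have integral at most $\eps_R$. So the $\rho_n$ are uniformly integrable. They are tight by \eqref{tail}. Vitali's theorem gives $\rho_n\to\rho$ in $L^1$.

Finally, Lemma \ref{form} gives $\kappa_j(w_n)\to\kappa_j(w)$. By Fatou's lemma, $\sum E(\kappa_j(v))\le\|v\|^2$ therefore holds for every $v\in\BB$. The second part of Lemma \ref{form} now gives $\sum_{j>2R+1}E(\kappa_j(w_n))\le\eps_R$ for integers $R$. Hence the sum in \eqref{trace} also passes to the limit.
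\end{proof}

\section{The Gardner equation along the solitons}\label{secsol}

We first control the correction $\mu$ in the phase, using Kato's smoothing identity \cite{Kato}.

\begin{lem}\label{drift}
For Schwartz solutions with values in $\BB$, all $x$ and all $t\ge1$,
\[ |\mu(t,x)-\mu(0,x)|\lesssim t^{1/3}. \]
\end{lem}

\begin{proof}
Let $L=t^{2/3}$ and $\chi=\frac12(1+\tanh\frac{\cdot-x}L)$. By \eqref{Gardner} and $8|w|^3\le w^4+16w^2$,
\[ \partial_t\int\chi w^2=\int\chi'''w^2-\chi'(3w_x^2+8w^3+3w^4)\le\frac CL-2\int\chi'w^4. \]
Therefore $\int_0^t\int\chi'(w^2+w^4)\lesssim1+t/L$. Since $\mu_t=-w_{xx}+6w^2+2w^3$ and $\|\chi'''\|\lesssim L^{-1}$, we obtain
\[ \Big|\int\chi'\,(\mu(t)-\mu(0))\Big|\lesssim1+t/L. \]
At every time $|\mu(y)-\mu(x)|\le|y-x|^{1/2}$, so $\int\chi'\mu$ differs from $\mu(x)$ by $O(L^{1/2})$.
\end{proof}

We return to the rough solution $w$.

\begin{prop}\label{sol}
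For each $j$ there is $C_j$ such that for $t\ge1$
\begin{gather}
\phi_j(t,x)^2\le C_je^{-\kappa_j|x-x_j(t)|},\label{loc}\\
\Big|x_j(t)-4\kappa_j^2t+\kappa_j^{-2}\int_0^{4\kappa_j^2t}w_0\Big|\le C_jt^{1/3}.\label{pos}
\end{gather}
If $t_n\to\infty$ and $w(t_n,\cdot+x_j(t_n))\wk V$ in $L^2$, then $\|V\|^2\ge E(\kappa_j)$, with equality only if $V=W_{\kappa_j}$.
\end{prop}

\begin{proof}
Consider first a Schwartz solution with data close to $w_0$. Let $-\kappa^2$ and $\phi$ be its $j$th eigenvalue and eigenfunction. All constants below are uniform over such solutions.

The diagonal of the resolvent kernel is $-\psi_+\psi_-/(2ika)$. Its residue at $i\kappa$ gives $\phi^2=|\psi_+\psi_-|/|a'(i\kappa)|$. By Lemma \ref{form}, $\kappa$ stays away from $0$ and from the other $\kappa_i$. So \eqref{prod}--\eqref{trace} give $|a'(i\kappa)|\gtrsim1$. At $k=i\kappa$ we have $\psi_-=c\psi_+$ with $c$ independent of $t$, and
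\[ e^{i\theta}=e^{-\kappa\Lambda},\qquad\Lambda(t,x)=x-4\kappa^2t+\kappa^{-2}\mu(t,x). \]
Hence \eqref{Fbd} gives
\[ \phi^2\lesssim\min\big(|c|e^{-2\kappa\Lambda},|c|^{-1}e^{2\kappa\Lambda}\big). \]
At $t=0$ the function $\phi$ is close to $\pm\phi_j(0)$, so half of its mass lies in a fixed bounded interval. This forces $|c|\approx1$. Thus $\phi^2\lesssim e^{-2\kappa|\Lambda|}$ at all times.

Now $\Lambda(t,x)-\Lambda(t,x')=x-x'+O(|x-x'|^{1/2})$. So $\Lambda(t,\cdot)$ has a zero $x^*$, and $\phi^2\lesssim e^{-\kappa|x-x^*|}$. In particular $x_j(t)=x^*+O(1)$. This proves \eqref{loc} and, by Lemma \ref{drift},
\[ \Big|x_j(t)-4\kappa^2t+\kappa^{-2}\int_0^{x_j(t)}w(0)\Big|\lesssim t^{1/3}. \]
Both bounds pass to the rough solution at each fixed $t$. The last one implies $x_j(t)-4\kappa_j^2t=O(t^{1/2})$. Changing the upper limit of the integral to $4\kappa_j^2t$ thus costs $O(t^{1/4})$, and \eqref{pos} follows.

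For the last claim let $\varphi_n=\phi_j(t_n,\cdot+x_j(t_n))$. By \eqref{coerc} and \eqref{sys}, both $\varphi_n$ and $\varphi_n^{[1]}$ are bounded in $H^1$. Along a subsequence they converge locally uniformly, and $\varphi_n\to\varphi$ in $L^2$ by \eqref{loc}. The system \eqref{sys} is linear in $w$, so it passes to the limit. Thus $\varphi$ is a normalised eigenfunction of $H_{\miura(V)}$ with eigenvalue $-\kappa_j^2$. Lemma \ref{bog} gives the inequality. In the case of equality $V$ is a translate of $W_{\kappa_j}$, and $\varphi^2$ is the same translate of $\frac{\kappa_j}2\sech^2(\kappa_jx)$. The translation is zero because $\int_{-\infty}^0\varphi^2=\frac12$.
\end{proof}

\section{The Gardner equation along the dispersive rays}\label{secray}

The bound \eqref{Fbd} degenerates near the real axis. We replace it by a harmonic majorant.

\begin{lem}\label{major}
Let $k_0>0$, $x\in\RR$, and let $w\in\BB$ be Schwartz. There is a positive harmonic function $h$ on the open first quadrant such that
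\[ |F^\pm(x,k)/a(k)|^2\le C(k_0)(1+h(k))\qquad(|k-k_0|\le k_0/10,\ \im k>0). \]
If $\int_{x-\ell}^{x+\ell}|w|\le C_0$ and $\ell\ge\ell_0(k_0,C_0)$, then $h(k_0+i/\ell)\le C(k_0,C_0)$.
\end{lem}

\begin{proof}
At the point $x$ put $I_\pm=\pm\im(\psi_\pm^{[1]}\bar\psi_\pm)$ and $L_\pm=|\psi_\pm|^2+|\psi_\pm^{[1]}|^2$. Since the Wronskian is $2ika$, multiplying out gives
\begin{equation}\label{h}
h:=\re\frac{\psi_+\psi_-+\psi_+^{[1]}\psi_-^{[1]}}{2ka}=\frac{I_+L_-+I_-L_+}{|2ka|^2}.
\end{equation}
Solutions of \eqref{sys} satisfy
\begin{equation}\label{green}
(\psi^{[1]}\bar\psi)'=|\psi^{[1]}|^2+(2w-k^2)|\psi|^2.
\end{equation}
In the quadrant this gives $I_+=\im(k^2)\int_x^\infty|\psi_+|^2$ and $I_-=\im(k^2)\int_{-\infty}^x|\psi_-|^2$, so $h>0$. For real $k>0$ we have $I_\pm=k$. There $h$ is comparable to $(|F^+|^2+|F^-|^2)/|a|^2$, locally uniformly in $k$.

Let $\Delta$ be the triangle in the upper half plane with base $[k_0/2,3k_0/2]$ and base angles $\pi/8$. The function
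\[ e(k)=\exp\big(-(k-k_0/2)^{-2}-(k-3k_0/2)^{-2}\big) \]
has modulus at most $1$ in $\Delta$, and at most $\exp(-c(\im k)^{-2})$ on the two slanted sides. By \eqref{Fbd} and \eqref{weak}, the subharmonic function $|eF^\pm/a|^2-Ch$ is at most $C$ on $\partial\Delta$ if $C=C(k_0)$ is large. The maximum principle proves the first claim.

Now let $k=k_0+i/\ell$. Gronwall's inequality in \eqref{Dirac} gives $|Y^+(x')|\approx|Y^+(x)|$ for $|x'-x|\le\ell$. Integrating \eqref{green} we find
\[ \ell L_+\lesssim\int_x^{x+\ell}|\psi_+|^2+|\psi_+^{[1]}|^2\lesssim L_++\int_x^{x+\ell}|\psi_+|^2. \]
Since $\im k^2=2k_0/\ell$, we get $I_+\gtrsim L_+$ for large $\ell$. Likewise $I_-\gtrsim L_-$. The two expressions in \eqref{h} now give $h\gtrsim L_+L_-/|2ka|^2\ge h^2$.
\end{proof}

Let $\mathbb H^2$ be the space of holomorphic $f$ on $\CC^+$ for which $|f|^2$ has a harmonic majorant. It is the conformal image of the Hardy space of the disc. In particular, if $f,g\in\mathbb H^2$ and $f=\bar g$ a.e.\ on $\RR$, then both are constant.

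\begin{lem}\label{hardy}
Let $f_n$ be holomorphic on half discs exhausting $\CC^+$ and continuous up to the boundary. Suppose that $|f_n|^2\le h_n$, where $h_n$ is harmonic and $\sup_nh_n(i)<\infty$. Then a subsequence converges locally uniformly in $\CC^+$. For any such subsequence the limit $f$ lies in $\mathbb H^2$, and $f_n\wk f$ in $L^2_{\rm loc}(\RR)$.
\end{lem}

\begin{proof}
The theorems of Harnack and Montel give the subsequence and a majorant for $|f|^2$. On a fixed half disc the $f_n$ are bounded in the Hardy space, where pointwise convergence then implies weak convergence. On compact parts of the open diameter, harmonic measure is comparable to Lebesgue measure.
\end{proof}

Fix $t_n\to\infty$ and put $\ell=\ell_n=t_n^{1/2}$. Choose Schwartz solutions $w_n$ with
\begin{equation}\label{approx}
\|w_n(0)-w_0\|+\|w_n(t_n)-w(t_n)\|\to0.
\end{equation}
Since $\int_0^xw_0=o(|x|^{1/2})$, Lemma \ref{drift} gives, for every $C$,
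\begin{equation}\label{musmall}
\sup_{|x|\le Ct_n}|\mu_n(t_n,x)|=o(\ell).
\end{equation}
Let $f_n$ be $1/a_n$ or $b_n/\bar a_n$. These functions are bounded by $1$, and by Proposition \ref{cont} they converge in $L^1_{\rm loc}(0,\infty)$ to $f=1/a$ or $b/\bar a$. For compact $I\subset(0,\infty)$ and $R>0$, continuity of translations gives
\[ \int_I\int_{-R}^R|f_n(k+\zeta/\ell)-f(k)|\,d\zeta\,dk\to0. \]
After passing to a subsequence, almost every $k_0>0$ is therefore \emph{regular} in the following sense: $|a(k_0)|^2-|b(k_0)|^2=1$, and for both choices $f_n(k_0+\cdot/\ell)\to f(k_0)$ in $L^1_{\rm loc}(\RR)$.

We rescale the solution around the ray $x=-12k^2t$ by setting
\[ v_{n,k}(y)=\ell\,w_n(t_n,-12k^2t_n+\ell y). \]

\begin{prop}\label{ray}
Let $k_0$ be regular and $v_n=v_{n,k_0}$. Suppose that along a subsequence $v_n\wk p_0$ and $e^{-2ik_0\ell y}v_n\wk p$ in $L^2_{\rm loc}$. Then for some $\alpha\in\CC$
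\[ p(y)=\alpha\exp\Big(-\frac{iy^2}{24k_0}-\frac{2i}{k_0}\int_0^yp_0\Big),\qquad|\alpha|^2=\frac{\rho(k_0)}{12k_0}. \]
\end{prop}

\begin{proof}
We pass to further subsequences freely. Write $x=-12k_0^2t_n+\ell y$, $k=k_0+\zeta/\ell$ and $\theta_0(y)=\theta_n(t_n,x,k_0)$. By \eqref{musmall},
\[ \vartheta_n:=\theta_n(t_n,x,k)-\theta_0=\zeta y+12k_0\zeta^2+\frac{4\zeta^3}\ell+\frac{\zeta\mu_n}{\ell kk_0}\longrightarrow\vartheta:=\zeta y+12k_0\zeta^2 \]
locally uniformly on $\RR\times\CC$. Also $\theta_0(y)=\theta_0(0)+k_0\ell y-k_0^{-1}\int_0^yv_n$, and the last integral converges locally uniformly. So for some real $\omega_0$,
\begin{equation}\label{q}
q_n:=e^{-2i\theta_0}v_n\wk q:=p\exp\Big(i\omega_0+\frac{2i}{k_0}\int_0^yp_0\Big).
\end{equation}

\emph{The limiting solutions.} Put $X_n^\pm(y,\zeta)=a_n(k)^{-1}e^{-i\theta_0\sigma_3}Y_n^\pm(t_n,x,k)$. Then $|e^{\mp i\vartheta_n}X_n^\pm|=|F_n^\pm/a_n|$. For fixed $y$, the integrals $\int_{x-\ell}^{x+\ell}|w_n|=\int_{y-1}^{y+1}|v_n|$ are bounded. By Lemma \ref{major}, Lemma \ref{hardy} thus applies to $e^{\mp i\vartheta_n}X_n^\pm(y,\cdot)$. In particular we may assume that $X_n^\pm(0,\cdot)$ converges locally uniformly in $\CC^+$.

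By \eqref{Dirac},
\[ \partial_yX_n^\pm=\begin{pmatrix}i\partial_y\vartheta_n&\beta_+(k)q_n\\ \beta_-(k)\bar q_n&-i\partial_y\vartheta_n\end{pmatrix}X_n^\pm,\qquad\partial_y\vartheta_n=\zeta+\frac{\zeta v_n}{\ell kk_0}. \]
The coefficients converge weakly in $L^2_{\rm loc}$. Gronwall's inequality, the Arzel\`a--Ascoli theorem and uniqueness for the limiting equation show that $X_n^\pm\to X^\pm$ locally uniformly on $\RR\times\CC^+$. With $\beta=\beta_+(k_0)$,
\begin{equation}\label{limode}
\partial_yX^\pm=\begin{pmatrix}i\zeta&\beta q\\ \bar\beta\bar q&-i\zeta\end{pmatrix}X^\pm.
\end{equation}
By Lemma \ref{hardy}, for every $y$ we have $e^{\mp i\vartheta}X^\pm\in\mathbb H^2$, and the boundary values of $X_n^\pm$ converge weakly to those of $X^\pm$.

For real $\zeta$, \eqref{ab} reads $\bar a_n^{-1}X_n^-=(X_n^+)^\#+(b_n/\bar a_n)X_n^+$. The coefficients are bounded and converge locally in measure to constants, so this relation passes to the limit. Moreover $\det(X_n^+,X_n^-)=1/a_n(k)$. By \eqref{weak} and Lemma \ref{hardy}, this tends to $1/a(k_0)$ in $\CC^+$.

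Let $Z$ be the matrix with columns $Z^+=a(k_0)X^+$ and $Z^-=X^-$, and let $r=b(k_0)/a(k_0)$. We have shown that for every $y$
\[ \det Z=1,\qquad Ze^{-i\vartheta\sigma_3}\in\mathbb H^2,\qquad Z^-=(Z^+)^\#+rZ^+\ \text{ a.e.\ on }\RR. \]

\emph{Comparison with the model.} Let $P$ and $\gamma$ be given by Lemma \ref{pc} for this $r$, so that $|\gamma|^2=\nu(k_0)$. Put $c=(48k_0)^{1/2}$ and $z=c\zeta+2y/c$. Then $z^2/4=\vartheta+y^2/c^2$. Hence $P(z)e^{-i\vartheta\sigma_3}$ and its inverse are bounded on $\CC^+$, and the entries of $C=ZP(z)^{-1}$ lie in $\mathbb H^2$. On the real line
\[ C=\big(Z^+,(Z^+)^\#\big)\big(P^+,(P^+)^\#\big)^{-1}, \]
so $C_{11}=\bar C_{22}$ and $C_{12}=\bar C_{21}$ there. Thus $C=C(y)$ does not depend on $\zeta$.

Inserting $Z=C(y)P(z)$ into \eqref{limode} gives
\[ \begin{pmatrix}i\zeta&\beta q\\ \bar\beta\bar q&-i\zeta\end{pmatrix}=C'C^{-1}+C\left[i\Big(\zeta+\frac{2y}{c^2}\Big)\sigma_3+\frac2c\begin{pmatrix}0&\gamma\\ \bar\gamma&0\end{pmatrix}\right]C^{-1}. \]
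The coefficient of $\zeta$ shows that $C$ is diagonal. The diagonal entries then give $C(y)=C(0)e^{-iy^2\sigma_3/c^2}$. The off-diagonal entries show that $q$ is a constant multiple of $e^{-2iy^2/c^2}$, and their product gives $|\beta q|^2=4|\gamma|^2/c^2$. Since $|\beta|^2=1+k_0^{-2}$, the claim follows from \eqref{q}.
\end{proof}

\section{Soliton resolution and asymptotic stability}\label{secres}

Let $A(\xi)=\rho(\xi/2)^{1/2}$, so that $\|A\|^2=2\int_\RR\rho$. Proposition \ref{cont} gives
\begin{equation}\label{budget}
\|w(t)\|^2=\|A\|^2+\sum_jE(\kappa_j).
\end{equation}
Fix an even function $\chi$ with $0\le\chi\le1$, $\chi(0)=1$ and $\hat\chi\in C_0^\infty$. For $0<\eps\le1$ put
\[ g_\eps(t,x)=\chi\Big(\frac x{\eps\sqrt t}\Big)\,\big(e^{t\partial_x^3}w(t)\big)(x). \]

\begin{prop}\label{limits}
As $t\to\infty$, we have $w(t,\cdot+x_j(t))\wk W_{\kappa_j}$ for every $j$, and $|\widehat{g_\eps}(t)|\to A$ locally in measure for every $\eps$.
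\end{prop}

\begin{proof}
It suffices to prove both claims along a subsequence of an arbitrary sequence $t_n\to\infty$. We use the notation of Section \ref{secray}. We may assume that almost every $k>0$ is regular, and that $w(t_n,\cdot+x_j(t_n))\wk V_j$ for all $j$.

Let $\omega(y)=1/(\pi(1+y^2))$, $\HH=L^2(\omega\,dy)$ and $\Omega(y)=\int_y^\infty\omega$. By Fubini's theorem,
\[ \int_0^\infty\|v_{n,k}\|_\HH^2\,24k\,dk=\int w_n(t_n,x)^2\,\Omega(x/\ell)\,dx. \]
By \eqref{pos}, the points $x_j(t_n)$ separate from each other and $x_j(t_n)/\ell\to\infty$. With \eqref{approx} and \eqref{budget} this gives
\begin{equation}\label{upper}
\limsup_n\int_0^\infty\|v_{n,k}\|_\HH^2\,24k\,dk\le\|A\|^2-\sum_j\big(\|V_j\|^2-E(\kappa_j)\big).
\end{equation}
Every term of the sum is nonnegative, by Proposition \ref{sol}.

For the matching lower bound, fix an injective compact operator $K$ on $\HH$ of norm at most $\frac12$. Its purpose is to detect the weak limit $p_0$. Put
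\[ d_n(k)=\|v_{n,k}\|_\HH^2-\|Kv_{n,k}\|_\HH^2\ge\tfrac34\|v_{n,k}\|_\HH^2. \]
We claim that for regular $k$
\begin{equation}\label{lower}
\liminf_nd_n(k)\ge\frac{\rho(k)}{6k}.
\end{equation}
If the left side is finite, choose a subsequence attaining it along which $v_{n,k}\wk p_0$ and $e^{-2ik\ell y}v_{n,k}\wk p$ in $\HH$. The functions $p_0$, $pe^{2ik\ell y}$ and $\bar pe^{-2ik\ell y}$ are asymptotically orthogonal, and $v_{n,k}$ is real. Bessel's inequality gives $\liminf\|v_{n,k}\|_\HH^2\ge\|p_0\|_\HH^2+2\|p\|_\HH^2$. Since $Kv_{n,k}\to Kp_0$ and $\int\omega=1$, Proposition \ref{ray} yields \eqref{lower}.

The integral of $\rho(k)/(6k)$ against $24k\,dk$ over $(0,\infty)$ is exactly $\|A\|^2$. So \eqref{upper}, \eqref{lower} and Fatou's lemma force
\begin{gather*}
\|V_j\|^2=E(\kappa_j)\quad\text{for all }j,\\
\int_0^\infty\|Kv_{n,k}\|_\HH^2\,k\,dk\to0,\qquad\int_0^\infty\Big|d_n(k)-\frac{\rho(k)}{6k}\Big|\,k\,dk\to0.
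\end{gather*}
In the last statement the negative part is handled by dominated convergence. Proposition \ref{sol} now gives $V_j=W_{\kappa_j}$. Along a further subsequence, for almost every $k$, the sequence $v_{n,k}$ is bounded in $\HH$ and converges weakly to $0$.

Fix a regular $k$ with this property and put $p_n=e^{-2ik\ell y}v_{n,k}$. By Proposition \ref{ray}, every subsequence has a further subsequence along which $p_n\wk\alpha e^{-iy^2/(24k)}$ in $\HH$, where $12k|\alpha|^2=\rho(k)$. Then, as distributions,
\[ \hat p_n(\eta)\to\alpha\sqrt{12k}\,e^{-i\pi/4}e^{6ik\eta^2}. \]
Let $f_n=e^{t_n\partial_x^3}w_n(t_n)$. A change of variables gives
\[ \hat f_n(2k+\eta/\ell)=e^{16ik^3t_n}e^{-6ik\eta^2-i\eta^3/\ell}\,\hat p_n(\eta). \]
So $e^{-16ik^3t_n}\hat f_n(2k+\cdot/\ell)$ converges as a distribution to a constant of modulus $A(2k)$. The Fourier transform of $\chi(\cdot/(\eps\ell))f_n$ at $2k$ equals
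\[ \frac\eps{\sqrt{2\pi}}\int\hat\chi(\eps\eta)\,\hat f_n(2k+\eta/\ell)\,d\eta, \]
and hence its modulus tends to $A(2k)$. Negative frequencies follow because $f_n$ is real. By \eqref{approx} we may replace $w_n$ by $w$, which proves the second claim.
\end{proof}

\begin{prop}\label{gardres}
Put $z_J(t)=w(t)-\sum_{j\le J}W_{\kappa_j}(\cdot-x_j(t))$ and $\delta_J=\sum_{j>J}E(\kappa_j)$, and let $\widehat{w_+}=A$. There is a slow phase $\Psi$ such that for every $J$
\[ \limsup_{t\to\infty}\big\|z_J(t)-e^{-t\partial_x^3}e^{i\Psi(t,D)}w_+\big\|^2\le\delta_J. \]
\end{prop}

\begin{proof}
Proposition \ref{limits} and \eqref{budget} give $\|z_J(t)\|^2\to\|A\|^2+\delta_J$. The Airy estimate $\|e^{t\partial_x^3}W_\kappa\|_{L^\infty}\lesssim t^{-1/3}$ shows that
\[ \big\|g_\eps-\chi(\cdot/(\eps\sqrt t))\,e^{t\partial_x^3}z_J\big\|\lesssim_Jt^{1/4-1/3}. \]
Since $\chi^2+(1-\chi)^2\le1$, we obtain, uniformly in $\eps\le1$,
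\begin{equation}\label{pyth}
\|g_\eps\|^2+\|e^{t\partial_x^3}z_J-g_\eps\|^2\le\|A\|^2+\delta_J+o(1).
\end{equation}
As $J$ is arbitrary, $\limsup_t\|g_\eps\|\le\|A\|$. Together with convergence in measure, this gives $|\widehat{g_\eps}|\to A$ in $L^2$ for each fixed $\eps$. Choose $\eps=\eps(t)\to0$ so slowly that this remains true for $g=g_{\eps(t)}(t)$. Then \eqref{pyth} gives
\[ \limsup_t\|e^{t\partial_x^3}z_J-g\|^2\le\delta_J. \]
It remains to find a slow phase with $\|\hat g-|\hat g|e^{i\Psi}\|\to0$.

We have $\|\partial_\xi\hat g\|=\|xg\|\lesssim\eps\sqrt t$. Let $h=(\eps t)^{-1/2}$ and $\xi_m=mh$ for $m\ge0$. Choose arguments $\Psi(\xi_m)$ of $\hat g(\xi_m)$ whose consecutive differences are at most $\pi$ in modulus. Interpolate linearly on $\xi>0$ and extend to an odd function. The Lipschitz constant on $\xi>0$ is at most $\pi\sqrt{\eps t}=o(t^{1/2})$. Elementary geometry gives
\[ |\hat g(\xi_m)|\,|\Psi(\xi_{m+1})-\Psi(\xi_m)|\le\pi|\hat g(\xi_{m+1})-\hat g(\xi_m)|. \]
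Hence $|\hat g-|\hat g|e^{i\Psi}|\lesssim\int_{\xi_m}^{\xi_{m+1}}|\partial_\xi\hat g|$ on $(\xi_m,\xi_{m+1})$. Since $g$ is real, summation gives $\|\hat g-|\hat g|e^{i\Psi}\|\lesssim h\|\partial_\xi\hat g\|\lesssim\sqrt\eps$.
\end{proof}

A slow phase does not destroy dispersion.

\begin{lem}\label{disp}
Let $\Phi$ be a slow phase, $\hat f\in C_0^\infty(\RR\setminus\{0\})$ and $f(t)=e^{-t\partial_x^3}e^{i\Phi(t,D)}f$. Then $\|f(t)\|_{L^\infty}\to0$. Moreover there is $c>0$ such that $\|f(t)\|_{H^m(-ct,\infty)}\to0$ for every $m$.
\end{lem}

\begin{proof}
We integrate by parts once in $\int e^{i(x\xi+t\xi^3)}e^{i\Phi}\hat f\,d\xi$. The part of the support of $\hat f$ where $|x+3t\xi^2|\le t^{3/4}$ has measure $O(t^{-1/4})$, and the rest contributes $O(t^{1/2}t^{-3/4})$. If $x>-ct$ with $c$ small, then $x+3t\xi^2\gtrsim t+|x|$ on the support. There $|\partial_x^mf(t,x)|\le o(t^{1/2})(t+|x|)^{-1}$.
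\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The bound $\sum\kappa_j^3<\infty$ follows from \eqref{budget}. Let $v(t)=e^{-t\partial_x^3}e^{i\Psi(t,D)}w_+$. We have $\|fv\|_{H^{-1}}\lesssim\|f\|\min(\|v\|,\|v\|_{L^\infty})$. So Lemma \ref{disp} and density give $\sup_{\|f\|\le1}\|fv(t)\|_{H^{-1}}\to0$. Products of distinct solitons tend to $0$ in $L^1$. Therefore
\[ \miura\Big(\sum_{j\le J}W_{\kappa_j}(\cdot-x_j)+v\Big)=\sum_{j\le J}Q_{\kappa_j}(\cdot-x_j)+(\partial_x+2)v+o_{H^{-1}}(1). \]
Now $(i\xi+2)A(\xi)=e^{i\arctan(\xi/2)}\widehat{u_+}(\xi)$, and $\miura:L^2\to H^{-1}$ is Lipschitz on bounded sets. Proposition \ref{gardres} thus proves the case $s=-1$, with $\Phi=\Psi+\arctan(\xi/2)$.

Let $s>-1$, and let $\Pi_\lambda$ be the projection onto frequencies $|\xi|\le\lambda$. For fixed $\lambda$, the case $s=-1$ shows that $\Pi_\lambda$ applied to the remainder tends to zero in $H^s$, in the iterated limit. Proposition \ref{tight} shows that $u(t)$ is bounded in $H^s$ and has uniformly small high frequencies. The same holds asymptotically for the solitons, uniformly in $J$, since
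\[ \lim_{t\to\infty}\Big\|\sum_{j\le J}Q_{\kappa_j}(\cdot-x_j)\Big\|_{H^{s+1}}^2=\sum_{j\le J}\|Q_{\kappa_j}\|_{H^{s+1}}^2\lesssim\sum_j\kappa_j^3. \]
It follows that $\|\Pi_\lambda u_+\|_{H^s}$ is bounded independently of $\lambda$, so $u_+\in H^s$. The high frequencies of all three terms are now uniformly small, and letting $\lambda\to\infty$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{traj}]
Up to a constant, $U(x)=w_0(x)+\int_0^x(2w_0+w_0^2)$. Thus $\bar U(x)=2\int_0^xw_0+O(1)=o(x^{1/2})$, and the claim is \eqref{pos}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stab}]
The operators $e^{-t\partial_x^3}e^{i\Phi(t,D)}$ are unitary on $H^s$. Approximate $u_+$ in $H^s$ by functions as in Lemma \ref{disp}. It follows that the radiation tends to zero in $H^s(-L(t),\infty)$, and in $L^\infty$ if $s>\frac12$. Theorem \ref{main} now gives (1) and (2). By Theorem \ref{traj}, each soliton with $4\kappa_j^2<\gamma$ tends to zero in $H^s(\gamma t,\infty)$, so (3) follows from (1).
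\end{proof}

\appendix
\section{Schr\"odinger operators with Miura potentials}

For $w\in\BB$, the operator $H_{\miura(w)}$ is defined by the form
\[ \mathfrak q_w(f)=\int|f'-wf|^2+2w|f|^2\,dx,\qquad f\in H^1. \]
It satisfies $|\mathfrak q_w(f)-\mathfrak q_{\tilde w}(f)|\lesssim\|w-\tilde w\|\,\|f\|_{H^1}^2$. As $\BB$ is small,
\begin{equation}\label{coerc}
\mathfrak q_w(f)\ge\tfrac34\|f'\|^2-\tfrac14\|f\|^2.
\end{equation}
The perturbation is relatively form compact, so the essential spectrum is $[0,\infty)$. The Wronskian of two solutions of \eqref{sys} is constant. Hence the negative eigenvalues are simple, and each eigenfunction is a multiple of both $\psi_+$ and $\psi_-$. An eigenfunction cannot vanish on an interval, so $x_j$ is well defined and depends continuously on $\phi_j\in L^2$. We put $\kappa_j(w)=0$ if there are fewer than $j$ negative eigenvalues.

\begin{lem}\label{form}
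Each $\kappa_j:\BB\to[0,\frac12]$ is continuous. Where $\kappa_j>0$, the normalised eigenfunction depends continuously on $w$, up to sign. For integers $R\ge1$,
\[ \kappa_{j+2R+1}(w)\le\kappa_j(w1_{|x|>R}). \]
\end{lem}

\begin{proof}
The first assertions follow from the form bounds, the min-max principle and norm resolvent continuity.

Let $\tilde w=w1_{|x|>R}$, and let $f\in H^1$ vanish at the $2R+1$ integers in $[-R,R]$. Put $f_1=f1_{|x|\le R}$ and $f_2=f-f_1$. Then $\mathfrak q_w(f)=\mathfrak q_w(f_1)+\mathfrak q_{\tilde w}(f_2)$. The first term is nonnegative by \eqref{coerc} and Poincar\'e's inequality. Under at most $j-1$ further linear conditions, the second is at least $-\kappa_j(\tilde w)^2\|f\|^2$. The min-max principle gives the claim.
\end{proof}

The next lemma is essentially the one-soliton case of the variational characterisation in \cite{KV2}. In the variable $w$ it follows by completing a square.

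\begin{lem}\label{bog}
Let $w\in\BB$, $\kappa>0$, and let $-\kappa^2$ be an eigenvalue of $H_{\miura(w)}$. Then $\|w\|^2\ge E(\kappa)$, with equality exactly for the translates of $W_\kappa$.
\end{lem}

\begin{proof}
Since $E$ is strictly increasing, it suffices to treat the ground state $\phi>0$. By \eqref{sys} and Lemma \ref{jost}, the function $m=\phi^{[1]}/\phi$ satisfies
\[ m'=\kappa^2-m^2+2w(1-m),\qquad m(\pm\infty)=\mp\kappa. \]
Let $g(m)=(\kappa^2-m^2)/(1-m)$ for $|m|\le\kappa$, and $g=0$ otherwise. Let $G'(m)=g(m)/(1-m)$. Then $w^2+(G(m))'=(w+g(m))^2$. Hence
\[ \|w\|^2=\int_{-\kappa}^\kappa\frac{\kappa^2-m^2}{(1-m)^2}\,dm+\|w+g(m)\|^2=E(\kappa)+\|w+g(m)\|^2. \]
Equality means $w=-g(m)$, that is, $m'=-|\kappa^2-m^2|$. Since $m$ has a zero, $m=-\kappa\tanh\kappa(x-x_0)$. For $\kappa x_0=\artanh\kappa$, the addition formula gives $-g(m)=W_\kappa$.
\end{proof}

\section{Parabolic cylinder functions}

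We derive the model solution of \cite{Its,DZ} in our normalisation.

\begin{lem}\label{pc}
Let $|r|<1$ and $\nu=-\frac1{2\pi}\log(1-|r|^2)$. There are $\gamma\in\CC$ with $|\gamma|^2=\nu$ and an entire matrix solution $P=(P^+,P^-)$ of
\begin{equation}\label{pcode}
P'(z)=\begin{pmatrix}iz/2&\gamma\\ \bar\gamma&-iz/2\end{pmatrix}P(z)
\end{equation}
such that $\det P=1$, $Pe^{-iz^2\sigma_3/4}$ is bounded on $\im z\ge0$, and $P^-=(P^+)^\#+rP^+$ on $\RR$.
\end{lem}

\begin{proof}
We use the following facts from \cite[\S\S16.5--16.61]{WW}. The functions $D_p$ are entire, and
\[ D_p'=-\tfrac\sigma2D_p+pD_{p-1},\qquad D_{p-1}'=\tfrac\sigma2D_{p-1}-D_p. \]
As $\sigma\to\infty$ with $|\arg\sigma|\le\frac\pi2$, we have $e^{\sigma^2/4}D_p(\sigma)=\sigma^p(1+o(1))$. For $\frac\pi2\le\arg\sigma\le\frac{3\pi}4$ the same holds with an additional error $O(|\sigma^{-p-1}e^{\sigma^2/2}|)$.

Let $|\gamma|^2=\nu$, $\sigma=e^{-i\pi/4}z$, and
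\begin{align*}
X(z)&=e^{\pi\nu/4}\big(D_{-i\nu}(\sigma),\ e^{-3\pi i/4}\bar\gamma D_{-i\nu-1}(\sigma)\big),\\
\tilde X(z)&=\big(-\overline{X_2(-\bar z)},\ \overline{X_1(-\bar z)}\big).
\end{align*}
Both vectors solve \eqref{pcode}, and $e^{-iz^2/4}X$ and $e^{iz^2/4}\tilde X$ are bounded on $\im z\ge0$. On the real line $|X_1|\to1$ and $X_2\to0$ at $+\infty$, while $|X_1|\to e^{\pi\nu}$ at $-\infty$. In particular the constant $|X_1|^2-|X_2|^2$ equals $1$.

Hence $\tilde X=a_0X^\#+b_0X$ on $\RR$, with constants satisfying $|a_0|^2-|b_0|^2=1$. Evaluating $a_0=\det(X,\tilde X)$ at $+\infty$ gives $|a_0|=e^{\pi\nu}$, so $|b_0/a_0|=|r|$. The number $a_0$ depends only on $\nu$, and $b_0=\det(\tilde X,X^\#)$ is $\gamma$ times a function of $\nu$. Choose $\arg\gamma$ so that $b_0/a_0=r$, and take $P=(X,\tilde X/a_0)$.
\end{proof}

\section{Higher energies}

Raising the regularity by equicontinuity of orbits follows \cite{KV,KV2}. To cover all real $s$ we use the polynomial conservation laws of the Gardner equation; see \cite{MGK,KKL}.

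\begin{prop}\label{tight}
If $s\ge-1$ and $u_0\in H^s$, then $\sup_{t\ge0}\|u(t)\|_{H^s}<\infty$ and
\[ \lim_{\lambda\to\infty}\sup_{t\ge0}\|(1-\Pi_\lambda)u(t)\|_{H^s}=0. \]
\end{prop}

\begin{proof}
Let $w$ first be a Schwartz solution with values in $\BB$. For large imaginary $k$, the function $R=F_2^+/(\beta_-F_1^+)$ satisfies
\[ 2ikR=w-R'+\frac{2i}kwR-(1+k^{-2})wR^2,\qquad\log a=-(1+k^{-2})\int wR. \]
The usual expansion $R\sim\sum_{n\ge1}R_n(2ik)^{-n}$ therefore yields conserved quantities $\int wR_n$, where $R_0=0$, $R_1=w$ and
\[ R_{n+1}=-R_n'-4wR_{n-1}-w\sum_{i+j=n}R_iR_j+4w\sum_{i+j=n-2}R_iR_j. \]
By induction, a monomial of $R_n$ of degree $d$ with $l$ derivatives satisfies $d+l\le n\le2d+l-1$. So for $m\ge1$, the quantity $(-1)^m\int wR_{2m+1}$ equals $\|\partial_x^mw\|^2$ plus integrals of monomials with
\[ d\ge3,\qquad d+l\le2m+2,\qquad2d+l\ge2m+4. \]

For such a monomial put $e=2m+1-l-\frac d2$, so that $0<e<2m$ and $e\le\frac32(d-2)$. After integration by parts, two factors carry at most $m$ derivatives and the others at most $m-1$. Write $\|\partial_x^mw\|=\|w\|L^m$. By the Gagliardo--Nirenberg and Young inequalities, and since $\|w\|\le1$, the integral is bounded by
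\[ C\|w\|^dL^{2m-e}\le C\|w\|^{2+2e/3}L^{2m-e}\le\eps\|\partial_x^mw\|^2+C_\eps\|w\|^{2+4m/3}. \]
Consequently $\|\partial_x^mw(t)\|\lesssim\|\partial_x^mw(0)\|+\|w(0)\|^{1+2m/3}$.

Put $N_m(\lambda,u)=\|\partial_x^m(\partial_x+2\lambda)^{-1}u\|$. We have
\[ \|\partial_x^m(\partial_x+2)^{-1}w^2\|\lesssim\|\partial_x^m(w^2)\|_{L^1}\lesssim\|w\|\,\|\partial_x^mw\|. \]
Thus $N_m(1,\miura(w))\approx\|\partial_x^mw\|$ if $\|w\|$ is small depending on $m$. We apply this to $u^\lambda$, using $N_m(1,u^\lambda)=\lambda^{-m-1/2}N_m(\lambda,u)$ and $\|u_0^\lambda\|_{H^{-1}}\le\lambda^{-3/2}\|u_0\|$. For $\lambda\ge\lambda_0(m,\|u_0\|_{H^{-1}})$ we obtain
\begin{equation}\label{Nm}
N_m(\lambda,u(t))\lesssim N_m(\lambda,u_0)+\lambda^{-1}\|u_0\|^{1+2m/3}.
\end{equation}
For $m=0$, conservation of $\|w\|$ gives \eqref{Nm} without the last term. By approximation and Fatou's lemma, these bounds hold for all $u_0\in H^{m-1}$.

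Write $s=m-1+\sigma$ with $0\le\sigma<1$. If $\sigma=0$, then $\|(1-\Pi_\lambda)u(t)\|_{H^s}\lesssim N_m(\lambda,u(t))$, and the right side of \eqref{Nm} tends to $0$ by dominated convergence. If $\sigma>0$, then
\[ \|(1-\Pi_{2^n})u(t)\|_{H^s}^2\lesssim\sum_{i\ge n}4^{i\sigma}N_m(2^i,u(t))^2. \]
By \eqref{Nm} this is bounded by the tail of a convergent series independent of $t$, because $\sigma<1$ and $\sum_{i\ge0}4^{i\sigma}N_m(2^i,u_0)^2\lesssim\|u_0\|_{H^s}^2$. The low frequencies are controlled by \eqref{apriori}.
\end{proof}

\end{document}
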